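\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[in]{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\tensor}{\otimes}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{From graph complexes to the boundary of Outer space via a distinguished vertex}
\author{Claude}
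\date{Autonomous unpublished manuscript}

\begin{abstract}
Br\"uck and Gupta identified the simplicial boundary of Outer space, up to homotopy, with the complex of free factor systems of $F_n$. They showed that this complex, of dimension $2n-3$, is $(n-2)$-connected. We prove that it is homotopy equivalent to a wedge of $(2n-3)$-spheres, and that it is Cohen--Macaulay. This is the $\Out(F_n)$ analog of Rognes' connectivity conjecture.

The proof parallels, in the universal cover, a strategy of Carter and Ward: lower the genus of a graph complex at a distinguished vertex, and control the resulting legs by configuration spaces. As an application, commutative graph homology with arbitrary coefficients is the homology of $\Out(F_n)$ with coefficients twisted by a single cyclic module.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $F_n$ be the free group of rank $n\geq 2$. We start by comparing two vanishing statements for graphs of rank $n$.

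The first concerns Kontsevich's commutative graph complex $\mathsf{GC}(n)$. It is spanned over $\Q$ by connected graphs of rank $n$ with all vertices at least trivalent, oriented by an ordering of the edges. The degree is the number of edges, and the differential contracts edges which are not loops. Willwacher \cite{Wil} proved that
\begin{equation}\label{statement1}
H_k(\mathsf{GC}(n))=0 \quad\text{for } k<2n.
\end{equation}
Chan, Galatius and Payne \cite{CGP} gave a second proof using the moduli space of curves.

The second concerns marked graphs. The free splitting complex $\FS_n$ is a contractible simplicial complex \cite{Hat} which contains (unreduced) Outer space \cite{CV} as an open subset. The complement $\partial\FS_n$ is the \emph{simplicial boundary} of Outer space. Write $\mathsf{C}(n)$ for the integral chain complex of the pair $(\FS_n,\partial\FS_n)$, regraded by the number of edges. It is spanned by marked graphs, and
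$$\mathsf{GC}(n)=\mathsf{C}(n)\tensor_{\Out(F_n)}\Q, \qquad H_k(\mathsf{C}(n))\cong \tilde H_{k-2}(\partial\FS_n).$$
Br\"uck and Gupta \cite{BG} proved that $\partial\FS_n$ is $(n-2)$-connected, and that it is homotopy equivalent to the complex of free factor systems $\FF_n$ of Handel and Mosher \cite{HM}, which has dimension $2n-3$. Thus
\begin{equation}\label{statement2}
H_k(\mathsf{C}(n))=0 \quad\text{for } k\leq n \text{ and for } k\geq 2n.
\end{equation}

The degrees $n<k<2n-1$ are left open by Equation \ref{statement2}. Equation \ref{statement1} suggests that they carry no homology, but it sees only the rational coinvariants. The question is therefore whether the boundary of Outer space is spherical, as the Tits building and the curve complex are. For recent work on this boundary see Br\"uck \cite{Br}; we know of no connectivity bound for general $n$ better than $n-2$. Our main result answers the question.

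\begin{theorem}\label{thm1}
For every $n\geq 2$, the simplicial boundary of Outer space $\partial\FS_n$ and the complex of free factor systems $\FF_n$ are homotopy equivalent to a wedge of infinitely many spheres of dimension $2n-3$.
\end{theorem}

\subsection{Free products and the Cohen--Macaulay property}
The proof applies to the Outer space of any free product \cite{GL}. Let $G=A_1\ast\dots\ast A_c\ast F_r$ with each $A_i$ non-trivial, and let $\A$ be the set of conjugates of the $A_i$. We call $D(\A):=2r+c-1$ the \emph{depth} of $\A$. There is a chain complex $\mathsf{C}(G,\A;0)$ spanned by the open simplices of this Outer space, again graded by the number of edges (Definition \ref{Cdef}).

\begin{theorem}\label{thm2}
Suppose $c\geq 1$ or $r\geq 2$. Then $H_k(\mathsf{C}(G,\A;0))=0$ for all $k<D(\A)$.
\end{theorem}

When $G=F_n$ the sets $\A$ are the free factor systems. They form a poset with least element $\emptyset$ and greatest element $\{F_n\}$, whose proper part is $\FF_n$. Theorem \ref{thm2} lets us treat all of its intervals at once.

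\begin{theorem}\label{thm3}
Let $\A<\B$ be free factor systems of $F_n$. The open interval $(\A,\B)$ has dimension $D(\A)-D(\B)-2$, and is homotopy equivalent to a wedge of spheres of that dimension. That is, $\FF_n$ is homotopy Cohen--Macaulay.
\end{theorem}

\subsection{Application to graph homology}
By Theorem \ref{thm1}, the boundary has a single non-zero reduced homology group
$$\St_n:=\tilde H_{2n-3}(\partial\FS_n;\Z).$$
It governs the commutative graph complex with every choice of coefficients.

\begin{corollary}\label{cor1}
The $\Z[\Out(F_n)]$-module $\St_n$ is cyclic. For every subgroup $\Gamma\subset\Out(F_n)$ and every $\Q[\Gamma]$-module $W$ there are isomorphisms
$$H_k(\mathsf{C}(n)\tensor_\Gamma W)\cong H_{k-2n+1}(\Gamma;\St_n\tensor W).$$
In particular the left hand side is zero for $k<2n-1$. If $\Gamma$ is torsion free, the same holds for every $\Z[\Gamma]$-module $W$.
\end{corollary}

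A second consequence is that the rational homology of $\Out(F_n)$, with any coefficients, is carried entirely by the boundary.

\begin{corollary}\label{cor2}
For every $\Z[\Out(F_n)]$-module $W$, the map from equivariant homology
$$H_k^{\Out(F_n)}(\partial\FS_n;W)\to H_k(\Out(F_n);W)$$
is bijective for $k\leq 2n-4$ and surjective for $k=2n-3$. If $W$ is a $\Q$-vector space, it is surjective for all $k$.
\end{corollary}

\subsection{Connections and future directions}
Our strategy has a parallel in the work of Carter and Ward \cite{CW} on graph complexes with a distinguished vertex. They lower the genus of such a complex, from $2$ down to trees, at the cost of more structure at that vertex. The tree complexes which remain are cobar constructions of $\mathbf{FA}$-modules. After Petersen \cite{Pet} and Gadish--Hainaut \cite{GH}, these compute the compactly supported cohomology of configuration spaces of a wedge of circles, which lies in two adjacent degrees. We carry out versions of both steps before dividing by the group. The wedge of circles is then replaced by a tree, and the two degrees become one. This is what allows an induction on the genus which loses nothing.

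Several other ingredients have precedents for unmarked graphs. Cancelling a univalent external vertex against a multivalent one, and passing to internally connected graphs, are devices from \cite{LV,SW} which Willwacher uses to prove Equation \ref{statement1}. The acyclicity of graphs with a cut vertex is due to Conant, Gerlits and Vogtmann \cite{CGV}. Viewing legs as a configuration of points on a graph is the approach of \cite{BCGY}.

Theorem \ref{thm1} is the analog for $\Out(F_n)$ of Rognes' conjecture \cite{Rog} that the common basis complex of $R^n$ is $(2n-3)$-spherical for a local ring or Euclidean domain $R$. That complex is homotopy equivalent to the poset of partial direct sum decompositions \cite{BPW}, and the conjecture is a theorem of Miller, Patzt and Wilson when $R$ is a field \cite{MPW}. Br\"uck, Miller and Piterman have studied a version for $\Aut(F_n)$, in which free factors are not taken up to conjugacy; this is a different complex from $\FF_n$. For handlebodies, the analogous complex of non-simple disc systems was treated by Petersen and Wade \cite{PW}. We use none of these results, and we prove nothing about Rognes' conjecture for $R=\Z$.

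Our proof exhibits $\St_n$ as a quotient of a module induced from the tree representation of $S_{n+1}$. Making the relations explicit is a natural next problem.

\tableofcontents

{\bf Notation:} Chain complexes are bounded complexes of free abelian groups, and $(\Sigma^jC)_{j+k}=C_k$. We write $C\geq d$ if $H_k(C)=0$ for all $k<d$. This property passes from the graded pieces of a finite filtration to the whole complex. By the K\"unneth theorem, $C\geq d$ and $C'\geq d'$ imply $C\tensor C'\geq d+d'$. For a set $Y$ we write $\tilde\Z[Y]$ for the kernel of the augmentation $\Z[Y]\to\Z$. We put $\bar s=\{1,\dots,s\}$.

\section{Trees, graph complexes and configuration spaces}

In this section we define the graph complex of a free product and determine how it changes when a leg is added. We use basic Bass--Serre theory \cite{Serre} without further comment.

\subsection{Conventions for trees}\label{conv}
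By a \emph{free product} we mean a pair $(G,\A)$, where $G=A_1\ast\dots\ast A_c\ast F_r$ with each $A_i\neq 1$ and $\A$ is the set of all conjugates of the $A_i$. Its \emph{type} is $(r,c)$. The type depends only on the pair: $c$ is the number of conjugacy classes in $\A$, and $r$ is the rank of the quotient of $G$ by the subgroup generated by the members of $\A$.

A \emph{$(G,\A)$-tree} is a simplicial tree $T$ with a cocompact action of $G$ without inversions, whose edge stabilizers are trivial and whose non-trivial vertex stabilizers are exactly the members of $\A$. A vertex is \emph{special} if its stabilizer is non-trivial and \emph{neutral} otherwise. A member of $\A$ fixes exactly one vertex, so we identify the set of special vertices with $\A$. The quotient graph $G\backslash T$ has first Betti number $r$ and has $c$ special vertices.

For an orbit of edges $e$, let $\pi_e\colon T\to T/e$ be the map which collapses each edge in $e$. We call $e$ \emph{collapsible} if $T/e$ is again a $(G,\A)$-tree. This happens exactly when the image of $e$ in $G\backslash T$ is not a loop and has a neutral endpoint.

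Each tree below comes with a finite, possibly empty, list of chosen vertices, and every neutral vertex outside their orbits has valence at least $3$. Isomorphisms are $G$-equivariant and preserve each chosen vertex. Such a tree has no non-trivial automorphisms. To see this, let $Z$ consist of the special vertices and the translates of the chosen ones. An automorphism fixes $Z$ pointwise. If $Z\neq\emptyset$ then its convex hull is $T$, since a branch missing $Z$ would contain vertices arbitrarily far from the hull, contrary to cocompactness. If $Z=\emptyset$ then $G$ is free of rank at least $2$, and an automorphism fixes the ends of every axis. It then fixes a vertex, and we argue as before with the orbit of that vertex.

\subsection{The graph complex of a free product}
Call a triple $(r,c,s)$ \emph{stable} if $c\geq 1$ or $2r+s\geq 3$. For a stable triple, a \emph{tree with $s$ legs} is a $(G,\A)$-tree with chosen neutral vertices $x_1,\dots,x_s$ of valence one, lying in distinct orbits. The translates of the $x_i$ are the \emph{leaves}, and we identify the set of leaves with $G\times\bar s$. An edge is a \emph{leg} if it meets a leaf, and is \emph{internal} otherwise.

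Let $\det(T)$ be the top exterior power of the free abelian group on the orbits of internal edges, placed in degree equal to the number of these orbits. For a collapsible internal orbit $e$, define $\iota_e\colon\det(T)\to\det(T/e)$ by $\iota_e(e\wedge o)=o$.

\begin{definition}\label{Cdef}
For $(r,c,s)$ stable, define the chain complex
$$\mathsf{C}(G,\A;s)=\bigoplus_{T}\det(T),\qquad d=\sum_e\iota_e.$$
The direct sum is over isomorphism classes of trees with $s$ legs, and $e$ ranges over collapsible orbits of internal edges.
\end{definition}

Two orbits can be collapsed in one order if and only if they can be collapsed in the other, so $d^2=0$. The complex $\mathsf{C}(n)$ of the introduction is $\mathsf{C}(F_n,\emptyset;0)$.

\begin{example}\label{baseex}
Each of the following complexes has a single generator: $\mathsf{C}(1,\emptyset;3)$ in degree $0$, $\mathsf{C}(\Z,\emptyset;1)$ in degree $1$, and $\mathsf{C}(G,\{G\};0)$ in degree $0$ for $G\neq 1$.
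\end{example}

\subsection{Adding a leg}
Fix a stable triple and abbreviate $C=\mathsf{C}(G,\A;s)$. Let $Y$ be the empty set, the set $\A$ of special vertices, or the set $G\times\bar s$ of leaves. Then $Y$ is a set of vertices in every tree with $s$ legs, compatibly with the collapses $\pi_e$. Writing $C_\ast$ for cellular chains, define
$$K(Y)=\bigoplus_T C_\ast(T,Y)\tensor\det(T),\qquad d(x\tensor o)=\partial x\tensor o+(-1)^{|x|}\sum_e\pi_e(x)\tensor\iota_e(o).$$

\begin{lemma}\label{Klem}
We have $H_k(K(\emptyset))\cong H_k(C)$. If $Y\neq\emptyset$, then
$$H_k(K(Y))\cong\tilde\Z[Y]\tensor H_{k-1}(C).$$
\end{lemma}
\begin{proof}
The augmentations $C_\ast(T)\to\Z$ commute with the maps $\pi_e$, so they define a chain map $K(\emptyset)\to C$. Filter both sides by the degree of $\det(T)$. Since each $T$ is contractible, the map is a quasi-isomorphism on graded pieces, hence a quasi-isomorphism.

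If $Y\neq\emptyset$, consider the short exact sequence
$$0\to\Z[Y]\tensor C\to K(\emptyset)\to K(Y)\to 0.$$
The composite $\Z[Y]\tensor C\to K(\emptyset)\to C$ is induced by the augmentation of $\Z[Y]$. It is therefore split surjective, with kernel $\tilde\Z[Y]\tensor C$. The long exact sequence gives the result.
\end{proof}

\begin{proposition}\label{legprop}
There is an isomorphism of chain complexes $\mathsf{C}(G,\A;s+1)\cong K(G\times\bar s)$.
\end{proposition}
\begin{proof}
Let $T$ be a tree with $s$ legs, and let $\kappa$ be an edge of $T$ or a vertex which is not a leaf. For each $g\in G$ attach a new leg at $g\kappa$, using the midpoint if $\kappa$ is an edge. Let $x_{s+1}$ be the end of the leg indexed by $g=1$. This gives a tree $T_\kappa$ with $s+1$ legs.

Conversely, given a tree with $s+1$ legs, delete the last orbit of legs and smooth any neutral vertex which becomes bivalent. Because $(r,c,s)$ is stable, the result is a tree with $s$ legs, and the leg at $x_{s+1}$ determines a cell $\kappa$ in it. As trees have no automorphisms, this is a bijection between the bases of the two complexes.

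It remains to match signs. If $\kappa$ is a vertex, send $\kappa\tensor o$ to $o\in\det(T_\kappa)$. If $\kappa$ is an edge from $p$ to $q$, let $\kappa'$ and $\kappa''$ be the orbits of its halves at $p$ and at $q$, and send $\kappa\tensor o$ to $-\kappa'\wedge o$. Here $\kappa''$ takes the place of the orbit of $\kappa$ in $o$, and a leg is always directed toward its leaf. Reversing an internal edge changes the sign of both sides, so the map is well defined.

Now apply the differential to $-\kappa'\wedge o$. Collapsing $\kappa'$ gives $-p\tensor o$. If $\kappa$ is internal, collapsing $\kappa''$ gives $q\tensor o$; if $\kappa$ is a leg there is no such term, and $q$ is zero in the relative chains. Any other orbit $e$ is collapsible in $T_\kappa$ exactly when it is collapsible in $T$, and it contributes $-\kappa\tensor\iota_e(o)$. Since $\pi_e(\kappa)=0$ for $\kappa\in e$, the total is $d(\kappa\tensor o)$. When $\kappa$ is a vertex the two differentials agree term by term.
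\end{proof}

\begin{corollary}\label{legcor}
Let $(G,\A)$ be a free product of type $(r,c)$.
\begin{enumerate}
\item If $(r,c,0)$ is stable, then $H_k(\mathsf{C}(G,\A;1))\cong H_k(\mathsf{C}(G,\A;0))$.
\item If $G\neq 1$ and $\mathsf{C}(G,\A;1)\geq d$, then $\mathsf{C}(G,\A;s)\geq d+s-1$ for all $s\geq 1$.
\item For $s\geq 3$, the homology of $\mathsf{C}(1,\emptyset;s)$ is concentrated in degree $s-3$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{Klem} and Proposition \ref{legprop}, adding a first leg does not change the homology. Each further leg shifts it up by one degree and tensors it with a free abelian group. For (3), start from Example \ref{baseex}.
\end{proof}

\begin{remark}
The group $G^s$ acts on $\mathsf{C}(G,\{G\};s)$ by moving the chosen leaves. The orbits of trees are the pointed $s$-trees of \cite{CW}, and each stabilizer is a product of copies of $G$, one for each flag at the special vertex. The homotopy orbits thus form the bar construction of the $\mathbf{FA}^{op}$-module $S\mapsto C_\ast(BG^S)$. For $G$ free, this is dual to the cobar construction which computes the compactly supported cohomology of configurations on a wedge of circles in \cite{CW}. Corollary \ref{legcor} is the universal cover version of the fact that this cohomology lies in two degrees.
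\end{remark}

\section{Genus reduction at a distinguished vertex}

The aim of this section is the following statement. By Corollary \ref{legcor}(1) it implies Theorem \ref{thm2}.

\begin{theorem}\label{mainthm}
Let $(G,\A)$ be a free product of type $(r,c)$ with $G\neq 1$. Then $\mathsf{C}(G,\A;1)\geq 2r+c-1$.
\end{theorem}

The argument has four steps:
\begin{enumerate}
\item Regard the end of the leg as a distinguished vertex, and enlarge the complex by allowing this vertex to have any valence.
\item Split each graph into petals at the distinguished vertex. Graphs with several petals contribute tensor products of smaller complexes.
\item Cut a single petal open at the distinguished vertex. If the valence is $h$, this lowers the genus by $h-1$ and creates $h$ legs.
\item Use Corollary \ref{legcor} to check that the legs make up for the lost genus, and induct.
\end{enumerate}
Throughout the section $G\neq 1$.

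\subsection{Based trees}
A \emph{based tree} is a $(G,\A)$-tree with one chosen neutral vertex $\ast$, which may have any valence $h\geq 1$. As always, neutral vertices outside the orbit of $\ast$ have valence at least $3$.

\begin{definition}
Let $\mathsf{Q}(G,\A)$ be the chain complex spanned by based trees. It is defined as in Definition \ref{Cdef}, except that \emph{all} orbits of edges count toward the orientation and the degree. The differential is the sum over those collapsible orbits whose collapse leaves $\ast$ neutral.
\end{definition}

Collapsing an edge at $\ast$ strictly increases the valence of $\ast$, and other collapses preserve it. So the trees in which $\ast$ has valence at least $h$ span a subcomplex $\mathsf{Q}^{\geq h}(G,\A)$. We omit $(G,\A)$ when it is clear.

\begin{lemma}\label{Qlem}
There is an isomorphism $\mathsf{Q}/\mathsf{Q}^{\geq 2}\cong\Sigma\,\mathsf{C}(G,\A;1)$. Moreover:
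\begin{enumerate}
\item If $c=0$, then $\mathsf{Q}$ is acyclic.
\item If $c\geq 1$, then $H_k(\mathsf{Q}^{\geq 2})\cong\tilde\Z[\A]\tensor H_{k-1}(\mathsf{C}(G,\A;0))$.
\end{enumerate}
\end{lemma}
\begin{proof}
A based tree with $\ast$ univalent is a tree with one leg, and the leg now contributes $1$ to the degree. This gives the first claim.

Collapsing the leg is a bijection from the trees with one leg attached at a neutral vertex to the based trees with $\ast$ of valence at least $2$. It identifies $\mathsf{Q}^{\geq 2}$ with the quotient of $\mathsf{C}(G,\A;1)$ by the span of the trees whose leg is attached at a special vertex.

If $c=0$ there are no special vertices, so $\mathsf{Q}$ is the mapping cone of an isomorphism. If $c\geq 1$, Proposition \ref{legprop} identifies $\mathsf{C}(G,\A;1)$ with $K(\emptyset)$, and hence $\mathsf{Q}^{\geq 2}$ with $K(\A)$, both formed with $s=0$. Now apply Lemma \ref{Klem}.
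\end{proof}

\subsection{Splitting into petals}
The \emph{petals} of a based tree $T$ are the closures of the components which remain when the image of $\ast$ is removed from $G\backslash T$. The differential of $\mathsf{Q}$ cannot decrease the number of petals. Indeed, a petal could only disappear if it were a single edge. That edge would be a loop or would end at a special vertex, and the differential collapses neither. Let $\mathsf{P}\subset\mathsf{Q}^{\geq 2}$ be the subcomplex spanned by trees with at least two petals.

\begin{definition}
Define $\mathsf{I}(G,\A)=\mathsf{Q}/\mathsf{P}$ and, for $h\geq 2$, let $\mathsf{I}^{\geq h}$ be the image of $\mathsf{Q}^{\geq h}$ in $\mathsf{I}$.
\end{definition}

Thus $\mathsf{I}$ is spanned by trees with one petal, and we have short exact sequences
\begin{equation}\label{ses}
0\to\mathsf{P}\to\mathsf{Q}^{\geq 2}\to\mathsf{I}^{\geq 2}\to 0,\qquad
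0\to\mathsf{I}^{\geq 2}\to\mathsf{I}\to\Sigma\,\mathsf{C}(G,\A;1)\to 0.
\end{equation}

\begin{lemma}\label{petallem}
The complex $\mathsf{P}$ has a finite filtration whose graded pieces are direct sums of complexes of the form
$$\mathsf{I}(G_1,\A_1)\tensor\dots\tensor\mathsf{I}(G_p,\A_p),\qquad p\geq 2.$$
Here each $(G_j,\A_j)$ is a free product with $G_j\neq 1$, and the types $(r_j,c_j)$ sum to $(r,c)$.
\end{lemma}
\begin{proof}
Filter by the number $p$ of petals. Let $T$ have $p$ petals. Let $T_j$ be the component through $\ast$ of the preimage of the $j$th petal, and let $G_j$ be its stabilizer. Then $G=G_1\ast\dots\ast G_p$, and $T_j$ is a based $(G_j,\A_j)$-tree with one petal, where $\A_j$ consists of the members of $\A$ contained in $G_j$. The types add because Betti numbers and numbers of special vertices add. Each $G_j$ is non-trivial, since otherwise $T_j$ would be a finite tree with a univalent neutral vertex other than $\ast$. In particular $p\leq r+c$.

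The differential on the graded piece collapses an edge in one petal, leaving it a single petal. So it preserves the set $\{G_1,\dots,G_p\}$, and the graded piece splits as a direct sum over such sets. Fix one of them. Any based $(G_j,\A_j)$-trees $T_j$ with one petal arise from a unique $T$, obtained from the forests $G\times_{G_j}T_j$ by identifying their copies of $g\ast$ for each $g\in G$. The subgroups $G_j$ are distinct, so no two factors are interchanged. The summand is therefore the stated tensor product.
\end{proof}

\subsection{Cutting a petal open}

\begin{lemma}\label{cutlem}
Suppose $(r,c)\neq(1,0)$ and let $h\geq 2$. Then $\mathsf{I}^{\geq h}/\mathsf{I}^{\geq h+1}$ is a direct sum of complexes of the form
$$\Sigma^h\,\mathsf{C}(G',\A';h),$$
where $(G',\A')$ is a free product of type $(r-h+1,c)$. In particular it is zero for $h>r+1$.
\end{lemma}
\begin{proof}
Let $T$ have one petal, with $\ast$ of valence $h$. The petal is not a single loop, because $(r,c)\neq(1,0)$. Collapse every edge of $T$ which does not meet the orbit of $\ast$. The result is a $G$-tree $S$, based at $\ast$, whose quotient consists of two vertices joined by $h$ edges. The differential on $\mathsf{I}^{\geq h}/\mathsf{I}^{\geq h+1}$ collapses only edges away from the orbit of $\ast$, so it preserves $S$. Hence the complex splits over isomorphism classes of $S$.

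Fix $S$, which has no automorphisms by Subsection \ref{conv}, and a vertex $u$ of $S$ outside the orbit of $\ast$. Let $G'$ be the stabilizer of $u$, and let $\A'$ consist of the members of $\A$ contained in $G'$. The neighbors of $u$ form a free $G'$-set with $h$ orbits. Choose representatives $x_1,\dots,x_h$.

For $T$ lying over $S$, let $T'$ be the preimage in $T$ of the closed star of $u$. It is a $(G',\A')$-tree with $h$ legs, ending at $x_1,\dots,x_h$. The graph $G'\backslash T'$ is obtained from $G\backslash T$ by separating the image of $\ast$ into $h$ leaves. So $(G',\A')$ has type $(r-h+1,c)$.

Conversely, any $(G',\A')$-tree with $h$ legs may be substituted equivariantly for the stars of the translates of $u$, and this gives a based tree over $S$. The two constructions are inverse to each other and commute with collapsing internal edges of $T'$. The $h$ orbits of legs account for the shift in degree.
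\end{proof}

We record the count of degrees which drives the induction. Let $h\geq 2$ and suppose that Theorem \ref{mainthm} holds for type $(r-h+1,c)$. If this type is not $(0,0)$, Corollary \ref{legcor}(2) gives
\begin{equation}\label{count1}
\mathsf{I}^{\geq h}/\mathsf{I}^{\geq h+1}\ \geq\ h+\bigl(2(r-h+1)+c-1\bigr)+(h-1)\ =\ 2r+c.
\end{equation}
If the type is $(0,0)$, then $c=0$ and $h=r+1$, and Corollary \ref{legcor}(3) gives
\begin{equation}\label{count2}
\mathsf{I}^{\geq r+1}\ \geq\ (r+1)+(r-2)\ =\ 2r-1.
\end{equation}

\subsection{Finishing the proof}

\subsubsection{Free groups}
First suppose $c=0$.

\begin{lemma}\label{Iacyclic}
If $c=0$, then $\mathsf{I}(G,\A)$ is acyclic.
\end{lemma}
\begin{proof}
Induct on $r$. Every factor in Lemma \ref{petallem} has $c_j=0$ and $1\leq r_j<r$, so $\mathsf{P}$ is acyclic; for $r=1$ it is zero. The complex $\mathsf{Q}$ is acyclic by Lemma \ref{Qlem}(1), hence so is $\mathsf{Q}/\mathsf{P}$.
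\end{proof}

We now prove Theorem \ref{mainthm} for $c=0$ by induction on $r$. The case $r=1$ is Example \ref{baseex}. For $r\geq 2$, Equations \ref{count1} and \ref{count2} show that $\mathsf{I}^{\geq 2}\geq 2r-1$. By Lemma \ref{Iacyclic}, the connecting map of the second sequence in Equation \ref{ses} is an isomorphism
\begin{equation}\label{connect}
H_k(\mathsf{C}(G,\emptyset;1))\cong H_k(\mathsf{I}^{\geq 2}).
\end{equation}
Hence $\mathsf{C}(G,\emptyset;1)\geq 2r-1$.

\subsubsection{Free products}
For $c\geq 1$ we prove the two statements
\begin{equation}\label{hyp}
\mathsf{C}(G,\A;1)\geq 2r+c-1\qquad\text{and}\qquad\mathsf{I}(G,\A)\geq 2r+c
\end{equation}
together, by induction on $r+c$. Both have just been established for $c=0$.

Since $c\geq 1$, the type $(0,0)$ does not occur in Lemma \ref{cutlem}. So Equation \ref{count1} gives $\mathsf{I}^{\geq 2}\geq 2r+c$. Every factor in Lemma \ref{petallem} has $r_j+c_j<r+c$, so by induction
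$$\mathsf{P}\ \geq\ \sum_j(2r_j+c_j)\ =\ 2r+c.$$
The first sequence in Equation \ref{ses} now gives $\mathsf{Q}^{\geq 2}\geq 2r+c$. By Lemma \ref{Qlem}(2),
$$\tilde\Z[\A]\tensor H_{k}(\mathsf{C}(G,\A;0))=0\quad\text{for }k<2r+c-1.$$

If $(r,c)\neq(0,1)$, then $A_1$ is a proper free factor of $G$ and has more than one conjugate. So $\tilde\Z[\A]$ is a non-zero free abelian group, and $\mathsf{C}(G,\A;0)\geq 2r+c-1$. If $(r,c)=(0,1)$, this bound holds trivially. Corollary \ref{legcor}(1) then gives the first statement in Equation \ref{hyp}. The second follows from the first, the bound on $\mathsf{I}^{\geq 2}$, and the second sequence in Equation \ref{ses}. This completes the proof of Theorems \ref{mainthm} and \ref{thm2}. \qed

\section{The boundary of Outer space}

We now specialize to free groups and pass from homology to homotopy type.

\subsection{Recollection of free factor systems}
A \emph{free factor system} of $F_n$ is a set $\A$ of subgroups such that $(F_n,\A)$ is a free product. We write $\A\leq\B$ if each member of $\A$ is contained in a member of $\B$. The depth $D(\A)=2r+c-1$ is zero for $\A=\{F_n\}$ and positive otherwise, and $D(\emptyset)=2n-1$.

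Let $\A\leq\B$, let $B_1,\dots,B_m$ represent the conjugacy classes in $\B$, and let $\A_j$ consist of the members of $\A$ contained in $B_j$. By the Kurosh subgroup theorem and malnormality of free factors (see \cite{HM}), $\A_j$ is a free factor system of $B_j$, and
\begin{equation}\label{product}
[\A,\B]\cong\prod_{j=1}^m[\A_j,\{B_j\}],\qquad D(\A)-D(\B)=\sum_{j=1}^mD(\A_j).
\end{equation}
In particular the depth is strictly decreasing. If $\A\neq\{F_n\}$, we can lower the depth by exactly one: adjoin a cyclic factor if $r\geq 1$, and merge two factors if $r=0$. It follows that every open interval $(\A,\B)$ has dimension $D(\A)-D(\B)-2$.

A \emph{free splitting} is a minimal, non-trivial action of $F_n$ on a simplicial tree with trivial edge stabilizers. The complex $\FS_n$ has one $(k-1)$-simplex for each free splitting with $k$ orbits of edges and no bivalent vertices. Faces are obtained by collapsing orbits.

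For $\A\neq\{F_n\}$, let $\FS(\A)\subset\FS_n$ be the subcomplex of splittings in which each member of $\A$ fixes a vertex. The non-trivial vertex stabilizers of such a splitting form a free factor system $\geq\A$. Call the simplex \emph{interior} if this system equals $\A$. The other simplices form a subcomplex $\partial\FS(\A)$. Interior simplices are exactly the $(F_n,\A)$-trees with no legs, so
\begin{equation}\label{relchains}
\mathsf{C}(F_n,\A;0)=\Sigma\, C_\ast(\FS(\A),\partial\FS(\A)).
\end{equation}
We use the following theorem, due to Hatcher \cite{Hat} for $\A=\emptyset$ and to Br\"uck and Gupta \cite{BG} in general.

\begin{theorem}\label{BGthm}
For $n\geq 2$ and every free factor system $\A\neq\{F_n\}$, the complex $\FS(\A)$ is contractible.
\end{theorem}

The next lemma is proved in \cite{BG} for $\A=\emptyset$.

\begin{lemma}\label{quillen}
The complex $\partial\FS(\A)$ is homotopy equivalent to the open interval $(\A,\{F_n\})$.
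\end{lemma}
\begin{proof}
Sending a splitting to its free factor system is an order-reversing map from the face poset of $\partial\FS(\A)$ to $(\A,\{F_n\})$. The preimage of the set of systems $\geq\B$ is the face poset of $\FS(\B)$, which is contractible. Apply Quillen's fiber lemma \cite[Proposition 1.6]{Qui}.
\end{proof}

\subsection{The fundamental group}

\begin{lemma}\label{pi1}
If $D(\A)\geq 4$, then $\partial\FS(\A)$ is simply connected.
\end{lemma}
\begin{proof}
Write $X=\FS(\A)$ and $\partial X=\partial\FS(\A)$. The quotient graph of an interior simplex has at least $m:=r+\max(c,1)-1$ edges. Since $D(\A)\geq 4$, one of the following holds: $m\geq 4$; or $m=3$ and $r\geq 1$; or $(r,c)=(2,1)$. If $m\geq 4$, then $\partial X$ contains the $2$-skeleton of the contractible complex $X$, and we are done.

In the other cases we define a retraction $\rho\colon\partial X\cup X^{(1)}\to\partial X$. Call a triangle \emph{good} if $\rho$ sends its boundary to a null-homotopic loop in $\partial X$. Triangles of $\partial X$ are good. If three faces of a tetrahedron are good, so is the fourth. If every triangle is good, then $\partial X$ is a retract of the simply connected complex $\partial X\cup X^{(2)}$, which proves the lemma.

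We describe simplices by their quotient graphs. Tetrahedra will be built by \emph{pulling} a set of half-edges at a vertex $v$ onto a new neutral vertex, joined to $v$ by a new edge. In the tree, this means choosing lifts of these half-edges at one lift of $v$ and folding their initial segments together equivariantly.

{\bf Case 1:} $m=3$ and $r\geq 1$. Here $X^{(1)}\subset\partial X$, and $\rho$ is the identity. The graph of an interior triangle $\tau$ is a rose or has only special vertices, so none of its edges is collapsible. We induct on the length of its shortest cycle.

Pull the two half-edges of a shortest cycle at one of its vertices onto a new vertex $w$. One face of the resulting tetrahedron is $\tau$. Collapsing an old edge which is a loop, or which does not meet $w$, gives a face in $\partial X$. Collapsing an old edge at $w$ which is not a loop gives an interior triangle with a shorter cycle, and this is good by induction. Hence $\tau$ is good.

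{\bf Case 2:} $(r,c)=(2,1)$. All vertices of $X$ lie in $\partial X$. The graph of an interior edge of $X$ is a rose with two loops at the special vertex $a$. The graph of an interior triangle has one further vertex $w$. Say it has shape $(t,u)$ if $t$ edges join $a$ to $w$ and there are $u$ loops at $w$. The possible shapes are $(1,1)$, $(1,2)$, $(2,1)$ and $(3,0)$.

A triangle of shape $(1,1)$ has exactly one interior side, and is obtained from that rose by pulling one loop off $a$. For each rose choose one such triangle, and let $\rho$ send the rose to the other two sides. The chosen triangles are good.

Two triangles of shape $(1,1)$ which pull different loops of the same rose are faces of the tetrahedron obtained by pulling both loops. The other two faces of this tetrahedron collapse a loop, so they lie in $\partial X$. Thus one of the two triangles is good if the other is. Applying this at most twice shows that every triangle of shape $(1,1)$ is good.

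Given a triangle of shape $(1,2)$ or $(2,1)$, pull a loop off $w$. Each of the other three faces of the resulting tetrahedron lies in $\partial X$ or has shape $(1,1)$, so the triangle is good. Finally, given a triangle of shape $(3,0)$, pull all three half-edges off $a$. The other three faces have shape $(1,2)$, so this triangle is good too.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
First consider an interval $(\A,\{F_n\})$, and put $D=D(\A)$. Its dimension is $D-2$. If $D\leq 2$, it is empty or discrete and there is nothing to prove. This includes the case $n=1$.

Suppose $D\geq 3$. By Lemma \ref{quillen}, Theorem \ref{BGthm} and Equation \ref{relchains},
\begin{equation}\label{shift}
\tilde H_j\bigl((\A,\{F_n\})\bigr)\cong\tilde H_j(\partial\FS(\A))\cong H_{j+2}(\mathsf{C}(F_n,\A;0)).
\end{equation}
By Theorem \ref{thm2} this is zero for $j<D-2$. If $D=3$, the interval is therefore a connected graph. If $D\geq 4$, it is simply connected by Lemma \ref{pi1}, and hence $(D-3)$-connected by the Hurewicz theorem. In both cases it is homotopy equivalent to a wedge of $(D-2)$-spheres.

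For a general interval we use Equation \ref{product}, discarding factors with one element. The proper part of a product of two bounded posets is the suspension of the join of their proper parts \cite[Theorem 5.1]{Wal}. If these proper parts are wedges of spheres of dimensions $D_1-2$ and $D_2-2$, the result is a wedge of spheres of dimension $D_1+D_2-2$. Induction on the number of factors completes the proof. \qed

\subsection{The top homology}
Taking $\A=\emptyset$ above, $\partial\FS_n\simeq\FF_n$ is a wedge of $(2n-3)$-spheres. The homology of $\mathsf{C}(n)$ is therefore $\St_n$, concentrated in degree $2n-1$.

\subsubsection{Proof of Corollary \ref{cor1}}
Consider $\mathsf{I}=\mathsf{I}(F_n,\emptyset)$. Corollary \ref{legcor}(1) and Equation \ref{connect} give an $\Aut(F_n)$-equivariant isomorphism $\St_n\cong H_{2n-1}(\mathsf{I}^{\geq 2})$. By Equation \ref{count1} we have $\mathsf{I}^{\geq 2}/\mathsf{I}^{\geq n+1}\geq 2n$. Hence there is a surjection
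$$H_{2n-1}(\mathsf{I}^{\geq n+1})\twoheadrightarrow\St_n.$$
In Lemma \ref{cutlem}, the summands of $\mathsf{I}^{\geq n+1}$ are indexed by the based markings of the graph with two vertices and $n+1$ parallel edges. The group $\Aut(F_n)$ permutes these transitively, with stabilizer $S_{n+1}$. So the source of the surjection is induced from the $S_{n+1}$-module $H_{n-2}(\mathsf{C}(1,\emptyset;n+1))$, twisted by the sign. The module $H_{n-2}(\mathsf{C}(1,\emptyset;n+1))$ is the integral tree representation of Robinson and Whitehouse \cite{RW}, whose restriction to $S_{n-1}$ is the regular representation. It is therefore cyclic, and so is $\St_n$.

The stabilizers of marked graphs are finite. So $\mathsf{C}(n)\tensor\Q$ is a complex of projective $\Q[\Gamma]$-modules, and if $\Gamma$ is torsion free then $\mathsf{C}(n)$ is a complex of free $\Z[\Gamma]$-modules. A bounded complex of projectives with homology in a single degree is chain homotopy equivalent to a shifted projective resolution of that homology. As $\St_n$ is free abelian, the stated isomorphisms follow. \qed

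\subsubsection{Proof of Theorem \ref{thm1}}
It remains to show that $\St_n$ has infinite rank. Let $W=\Lambda^nH_1(F_n;\Q)$. The cycles of $\mathsf{C}(n)\tensor_{\Out(F_n)}W$ in its top degree $3n-3$ are the functions on connected trivalent graphs of rank $n$ which satisfy the AS and IHX relations \cite{CoV}. The Lie algebra $\mathfrak{so}_3$ defines such a function \cite{BN}, and it is non-zero on the necklace of $n-1$ double edges. So $\St_n\neq 0$ by Corollary \ref{cor1}.

A non-zero element of $\St_n$ is a finitely supported cycle of top dimension in $\FF_n$. Every vertex of $\FF_n$ has an infinite orbit under $\Out(F_n)$, since a proper non-zero summand of $\Z^n$ has an infinite orbit under $GL_n(\Z)$. We may thus choose a sequence of translates of the cycle, each of which meets a vertex missed by all earlier ones. These translates are linearly independent. \qed

\subsubsection{Proof of Corollary \ref{cor2}}
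The pair $(\FS_n,\partial\FS_n)$ has no homology below degree $2n-2$. The same is then true of its equivariant homology with coefficients in any $W$. Since $\FS_n$ is contractible, its equivariant homology is $H_\ast(\Out(F_n);W)$, and the long exact sequence of the pair gives the first claim. The second follows because $\Out(F_n)$ has virtual cohomological dimension $2n-3$ \cite{CV}. \qed

\end{document}
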